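\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eu}{\chi_{\rm top}}
\newcommand{\IC}{{\rm IC}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hilb}{Hilb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
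\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{On the holomorphy conjecture for non-degenerate singularities in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Denef's holomorphy conjecture predicts that an Igusa zeta function twisted by a character of order $d$ has no poles unless $d$ divides the order of a monodromy eigenvalue. For Newton non-degenerate singularities it is known in at most three variables.

We prove, in any number of variables, that the local twisted zeta function of such a singularity, $p$-adic or topological, vanishes unless $d$ divides twice the order of a nearby monodromy eigenvalue. This establishes the conjecture for these singularities and all characters of odd order. The result is sharp: the factor two cannot be dropped for any even $d$. The Newton polyhedron need not be simplicial or convenient.
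\end{abstract}

\tableofcontents

\section{Introduction}

Let $f$ be a polynomial over a number field. The Igusa zeta function of $f$ twisted by a character $\chi$ can have a pole only if the order of $\chi$ divides one of the multiplicities of $f$ on an embedded resolution. These multiplicities depend on the resolution. The orders of the monodromy eigenvalues of $f$, each of which divides a multiplicity, do not. Denef \cite[Conjecture 4.4.2]{D1} conjectured that at almost all places the multiplicities can be replaced by the orders of the eigenvalues. This is the holomorphy conjecture. It has a version for the twisted topological zeta functions of Denef and Loeser \cite{DL2}, and it complements the monodromy conjecture; see the survey \cite{Ve2}.

Veys \cite{Ve1} proved the conjecture for curves. Denef and Veys \cite{DV} studied it for suspensions, and Rodrigues and Veys \cite{RV} for homogeneous polynomials. Lemahieu and Veys \cite{LVe} treated surfaces that are general for a toric idealistic cluster. Recently Artal Bartolo, Gonz\'alez P\'erez, Gonz\'alez Villa and Le\'on Cardenal \cite{AGGL} settled the topological version for suspensions of curves and for L\^e--Yomdin surfaces.

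The work closest to ours is that of Castryck, Ibadula and Lemahieu \cite{CIL}, who proved the conjecture for non-degenerate functions of three variables by examining the possible configurations of facets. The monodromy conjecture for non-degenerate functions has been carried beyond three variables, by Esterov, Lemahieu and Takeuchi \cite{ELT} in four variables and by Larson, Payne and Stapledon \cite{LPS} for simplicial Newton polyhedra.

In this paper we determine the orders $d$ for which the holomorphy conjecture holds for all non-degenerate singularities. The notation in the following statements is recalled in Section \ref{s2}.

\begin{theorem}\label{main}
Let $f\in\CC[x_1,\dots,x_n]$ be non-degenerate at the origin, and let $d\ge2$. Assume one of the following:
\begin{enumerate}
\item $Z^{(d)}_{{\rm top},f}(s)\ne0$;
\item $f$ is defined over a number field, and $Z_f(\chi,s)\neq0$ for a character $\chi$ of order $d$ at a place of good reduction.
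\end{enumerate}
Then $f$ has a nearby monodromy eigenvalue $\lambda$ such that $d$ divides $2\ord\lambda$.

If at most one of the variables occurs with exponent $1$ or $2$ in the monomials at the vertices of the Newton polyhedron, then $\lambda$ can be chosen so that $d$ divides $\ord\lambda$.
\end{theorem}

\begin{corollary}\label{odd}
The $p$-adic and the topological holomorphy conjectures hold for all odd $d$ and all non-degenerate singularities, in any number of variables.
\end{corollary}

The factor $2$ is needed for every even order.

\begin{proposition}\label{sharp}
For $r\ge2$ put
$$f_r=y^{r-2}z^{r-1}(x_2^2+x_1^2y+y^2z+yz^3),$$
and put $f_1=w^3+wf_2$. For every $r\ge1$ the polynomial $f_r$ is non-degenerate, and $2r$ divides the order of no monodromy eigenvalue at any point of $f_r^{-1}(0)$. Nevertheless $Z^{(2r)}_{{\rm top},f_r}$ has a pole. So does $Z_{f_r}(\chi,s)$ for every character of order $2r$ at every place of good reduction whose residue field has $q\equiv1\pmod{4r}$ elements.
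\end{proposition}

We do not classify facets. Instead we triangulate the Newton polyhedron, including its unbounded faces, and single out certain \emph{critical} simplices $G$, each with a lattice distance $N(G)$. They record the critical points of the polynomial obtained by transposing the matrix of exponents. Theorem \ref{main} follows from two facts. If $d$ divides no $N(G)$, the zeta functions vanish. Every maximal critical simplex yields an eigenvalue of order $N(G)$ or $N(G)/2$.

Section \ref{s2} contains the definitions and the known formulas. Critical simplices are introduced in Section \ref{s3}. They are the interior simplices that fail a condition from \cite{LPS}, which refines the notion of a $B_1$-face of \cite{LV,ELT}.

In Section \ref{s4} we prove the vanishing of the zeta functions (Theorem \ref{vanish}). We use a variant of the complex of Borisov and Mavlyutov \cite{BM}. The passage from simplices to arbitrary faces relies on sheaves on fans \cite{BBFK,BL} and on the method of \cite{DL1,Fu} for character sums.

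In Section \ref{s5} we show that a maximal critical simplex has a face with a non-zero local $h$-polynomial that carries a lattice point of the required order (Theorem \ref{block}). In Section \ref{s6} we show that such a face yields a nearby eigenvalue (Theorem \ref{near}). Section \ref{s7} proves Theorem \ref{main} and Proposition \ref{sharp}. The appendix states the results on toric varieties that we quote.

\begin{remark}
All our zeta functions are local at the origin. We make no claim about the global ones, which \cite{CIL} also treats for surfaces. By \cite{CIL}, four is the least possible number of variables in Proposition \ref{sharp}. We do not know whether the conjecture holds for $d=2$ in four variables.
\end{remark}

\section{The holomorphy conjecture for twisted zeta functions}\label{s2}

\subsection{The conjecture}

Let $f\neq0$ be a complex polynomial in $n$ variables with $f(0)=0$, and let $d\ge2$. Let $\pi$ be an embedded resolution of $f$, with components $E_i$, numerical data $(N_i,\nu_i)$ and open strata $E_I^\circ$. The twisted local topological zeta function is
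$$Z^{(d)}_{{\rm top},f}(s)=\sum_{I:\ d\mid N_i\ \forall i\in I}\eu\bigl(E_I^\circ\cap\pi^{-1}(0)\bigr)\prod_{i\in I}\frac1{N_is+\nu_i}.$$
Suppose that $f$ is defined over a number field. Consider a non-archimedean completion with valuation ring $\mathcal O$, maximal ideal $\mathfrak p$ and residue field $\FF_q$. For a character $\chi$ of $\mathcal O^\times$, extended by $\chi(0)=0$, the local Igusa zeta function is
$$Z_f(\chi,s)=\int_{\mathfrak p\times\dots\times\mathfrak p}\chi({\rm ac}\,f(x))\,|f(x)|^s\,|dx|.$$
It is a rational function of $q^{-s}$.

A number $\lambda$ is a \emph{nearby monodromy eigenvalue} if every neighborhood of $0$ contains a point $x\in f^{-1}(0)$ such that $\lambda$ is an eigenvalue of the monodromy on the cohomology of the Milnor fiber $\mathcal M_x$.

\medskip\noindent
{\bf Holomorphy Conjecture} (local form). Assume that $d$ divides the order of no nearby monodromy eigenvalue. Then $Z^{(d)}_{{\rm top},f}$ has no poles, and at almost all places $Z_f(\chi,s)$ has no poles for any $\chi$ of order $d$.

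\subsection{Twisted zeta functions and Newton polyhedra}

Let $\Gamma=\conv(\supp f)+\RR^n_+$ be the Newton polyhedron. For $k\in\RR_+^n$ put $\nu(k)=\sum k_i$ and $N(k)=\min_{v\in\Gamma}\langle k,v\rangle$, and let $\tau(k)$ be the face where the minimum is attained. Faces are non-empty, and sums over faces run over the compact ones. We write $f_\tau$ for the part of $f$ supported on $\tau$.

From now on $f$ is \emph{non-degenerate}: for every compact $\tau$, the polynomial $f_\tau$ has no critical point in $(\CC^*)^n$. By Euler's identity this is the usual condition that $f_\tau=0$ be smooth there.

For a compact face $\tau$, let $C_\tau$ be the cone over $\tau$ and $\Lambda_\tau$ the lattice of integer points in its linear span. Let $\psi$ be the linear function on this span that equals $1$ on $\tau$. The \emph{lattice distance} $N(\tau)$ is defined by $\psi(\Lambda_\tau)=\frac1{N(\tau)}\ZZ$. It is also the greatest common divisor of the values on $\tau$ of the integer linear functions that are constant on $\tau$. We write $\Vol(\tau)$ for the normalized lattice volume. Put
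$$S_\tau(t,T)=\sum_{k\in\ZZ^n_{>0},\ \tau(k)=\tau}t^{-\nu(k)}T^{N(k)}=\sum_{m\ge1}S_{\tau,m}(t)T^m .$$
Subdividing the dual cone of $\tau$ into regular cones writes $S_\tau$ as a sum of products of terms $1/(t^{\nu(\rho)}T^{-N(\rho)}-1)$. So $S_\tau$ is a rational function of degree at most $0$ in $T$, and the limit
$$J_\tau(s)=\lim_{t\to1}(t-1)^{n-\dim\tau}S_\tau(t,t^{-s})$$
exists. If the dual cone is simplicial with primitive generators $\rho_i$, then $J_\tau$ is its multiplicity divided by $\prod(N(\rho_i)s+\nu(\rho_i))$. By \cite[Th\'eor\`eme 5.3]{DL2},
\begin{equation}\label{top}
Z^{(d)}_{{\rm top},f}(s)=\sum_{\tau:\ d\mid N(\tau)}(-1)^{\dim\tau}\Vol(\tau)J_\tau(s).
\end{equation}

We say that $f$ has \emph{good reduction} at a place if its non-zero coefficients are units and, for every compact $\tau$, the number $N(\tau)$ is a unit and the reduction of $f_\tau$ has no critical point in $(\overline\FF_q^{\,*})^n$. By the Nullstellensatz this holds at almost all places.

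At such a place, let $\varpi$ be a uniformizer and substitute $x_i=\varpi^{k_i}u_i$ with units $u_i$. The function $\varpi^{-N(k)}f$ maps the Haar measure of each residue class of $u$ to a uniform measure on $f_{\tau(k)}(u)+\mathfrak p$. Hence $Z_f(\chi,s)=0$ if $\chi$ is non-trivial on $1+\mathfrak p$. If $\chi$ is a non-trivial character of $\FF_q^*$, we obtain Hoornaert's formula \cite[Theorem 3.4]{H}:
\begin{equation}\label{padic}
Z_f(\chi,s)=q^{-n}\sum_\tau L_\tau\,S_\tau(q,q^{-s}),\qquad L_\tau=\sum_{x\in(\FF_q^*)^n}\chi(f_\tau(x)).
\end{equation}

\subsection{Monodromy and Newton polyhedra}

For $\lambda\ne1$ and $x\in f^{-1}(0)$ put
$$\mu_\lambda(x)=\sum_j(-1)^j\dim H^j(\mathcal M_x;\CC)_\lambda,$$
where the subscript denotes the generalized eigenspace. We extend this constructible function by zero. Its value is the multiplicity of $\lambda$ in the monodromy zeta function $\zeta_{f,x}$. If $\lambda$ is an eigenvalue at some point, then $\mu_\lambda$ is not identically zero \cite[Lemma 4.6]{D2}.

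A compact face is a \emph{$V$-face} if its linear span is a coordinate subspace $\RR^I$. Varchenko's formula \cite{Va} reads
\begin{equation}\label{var}
\zeta_{f,0}(t)=\prod_{V\text{-faces }\tau}\bigl(1-t^{N(\tau)}\bigr)^{(-1)^{\dim\tau}\Vol(\tau)}.
\end{equation}

\section{Critical simplices}\label{s3}

\subsection{A triangulation of the orthant}

Let $\cV$ be the set of vertices of $\Gamma$, let $\cE=\{e_1,\dots,e_n\}$ be the standard basis, and let $\cA$ be their disjoint union. For $\varepsilon\in\RR^n$ consider the polyhedron
$$P(\varepsilon)=\{k\in\RR^n\mid\langle k,v\rangle\ge1\ (v\in\cV),\ \ k_i\ge\varepsilon_i\ (1\le i\le n)\}.$$
Its inequalities are labelled by $\cA$. A subset of $\cA$ is \emph{active} at $k$ if its inequalities are equalities there. Put $\one=(1,\dots,1)$.

\begin{lemma}\label{tri}
There are a simplicial complex $\cT$ of subsets of $\cA$ and an $n$-dimensional convex cone $\mathcal U\subset\RR^n$ containing $\one$ with the following properties.
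\begin{enumerate}
\item Every $G\in\cT$ is linearly independent, and the cones $\RR_+G$ form a fan with support $\RR^n_+$ and face poset $\cT$.
\item For $\varepsilon\in\mathcal U$ and all small $\delta>0$, every $G\in\cT$ is active at some point of $P(\delta\varepsilon)$.
\item For such $\varepsilon$ and $\delta$, let $k\in\RR^I$ satisfy the inequalities labelled by $\cA\cap\RR^I$. Then the cone generated by the labels in $\RR^I$ that are active at $k$ is subdivided by simplices of $\cT$ active at $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $c\in\RR^\cA$ put $P_c=\{k\mid\langle k,u\rangle\ge c_u\ \forall u\in\cA\}$. The minimal linear relations in $\cA$ define finitely many hyperplanes in $\RR^\cA$. For $c$ in an open chamber of this arrangement, $P_c$ is simple, and the sets active at its points form a complex satisfying (1).

A basis $G\subset\cA$ is active at a unique point $k_G(c)\in\RR^n$, which depends linearly on $c$. The signs of $\langle k_G(c),u\rangle-c_u$ are constant on the chamber. So the complex depends only on the chamber, and each of its simplices is still active at a point of $P_c$ when $c$ is in the closure of the chamber.

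The closed chambers cut the space of vectors $c=(1,\dots,1;\varepsilon)$ into polyhedra. Near $\varepsilon=0$ these are cones. The $n$-dimensional ones cover a neighborhood of $0$, and we choose one that contains the small positive multiples of $\one$. This gives $\cT$, $\mathcal U$ and (2).

For (3), let $w$ lie in the given cone. Write $w$ as a combination, with positive coefficients, of the elements of some $G\in\cT$. Then $G\subset\RR^I$, and $G$ is active at some $k'\in P(\delta\varepsilon)$. Both $k$ and the restriction of $k'$ minimize $\langle\cdot,w\rangle$ subject to the inequalities labelled by $\cA\cap\RR^I$. The two values are equal, so $G$ is active at $k$.
\end{proof}

We fix $\cT$ and call its elements \emph{simplices}. By (2) and (3), the simplices contained in $\cV$ triangulate the compact faces of $\Gamma$. A simplex is \emph{interior} if it lies in no coordinate hyperplane. It is a \emph{$V$-simplex} if its linear span is a coordinate subspace. Put
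$$H(G)=\Bigl\{b\in(\QQ/\ZZ)^G\ \Big|\ \sum_{u\in G}b_uu\in\ZZ^n\Bigr\},\qquad\deg b=\sum_{v\in G\cap\cV}b_v\in\QQ/\ZZ .$$
Let $N(G)$ be the order of the cyclic group $\deg H(G)$. For $F\subset G$, extension by zero gives $H(F)\subset H(G)$, so $N(F)$ divides $N(G)$.

\subsection{Apices}

\begin{definition}
An element $v\in G\cap\cV$ is an \emph{apex of $G$ in the direction $i$} if $v_i=1$ and $u_i=0$ for all other $u\in G$. A simplex is \emph{critical} if it is interior and none of its elements is an apex in exactly one direction.
\end{definition}

If $v$ is an apex in the direction $i$, then the $i$-th coordinate of $\sum b_uu$ is $b_v$. Thus
\begin{equation}\label{apex}
b_v=0\quad\text{for every }b\in H(G)\text{ and every apex }v\text{ of }G.
\end{equation}

\begin{example}
Let $f=x_1x_2^a+x_2^{c}$ with $c>a\ge2$. The maximal simplices are $\{(1,a),(0,c)\}$ and $\{(1,a),e_1\}$, with $N=c$ and $N=a$ respectively. The second is the only critical simplex.
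\end{example}

\subsection{The transposed polynomial}\label{transp}

For a maximal simplex $\widehat G$, let $z_u$ $(u\in\widehat G)$ be the coordinates of $\CC^{\widehat G}$. Put
$$y_i=\prod_{u\in\widehat G}z_u^{u_i},\qquad W=y_1+\dots+y_n .$$
This is the transpose of $\sum_{u\in\widehat G}x^u$ in the sense of Berglund and H\"ubsch \cite{BH}. The simplicial toric variety $X$ of the fan $\cT$ is covered by the finite quotients $\CC^{\widehat G}/H(\widehat G)$, and the $y_i$ are regular functions on $X$. We write $X_G$ for the closure of the orbit $O_G$ of a simplex $G$. It has dimension $n-|G|$, and it is complete if $G$ is interior.

\section{Fake poles of the twisted zeta functions}\label{s4}

\subsection{The statement and the plan of the proof}

\begin{theorem}\label{vanish}
Assume that $d$ divides $N(G)$ for no critical simplex $G$. Then $Z^{(d)}_{{\rm top},f}=0$, and $Z_f(\chi,s)=0$ for every character of order $d$ at a place of good reduction.
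\end{theorem}

We work with sheaves on the fan of the cones $C_\tau$; see (A1) in the appendix. To a sheaf $\cF$ we attach the rational function
$$Z(\cF)=\sum_\tau\Hilb(\cF(\tau);t)\,S_\tau(t,T),$$
where $\Hilb$ is the Hilbert series. We first realize its coefficients as Euler characteristics of complexes that are additive in $\cF$. We then show that these complexes are acyclic for certain sheaves built from $\cT$, and hence for their indecomposable summands $\cL_\sigma$. Finally we express both zeta functions through the functions $Z(\cL_\sigma)$ of these summands.

\subsection{A Koszul complex}

Let $\theta_1,\dots,\theta_n$ be the coordinate functions of $\RR^n$; they act on each $\cF(\tau)$. Let $\bigwedge$ be the exterior algebra of $(\RR^n)^*$, with generators $\epsilon_1,\dots,\epsilon_n$, and let $\iota_u$ be contraction with $u\in\RR^n$. For $m\ge1$ put
$$\cK_m(\cF)=\bigoplus_{k\in\ZZ^n_{>0},\ N(k)=m}\cF(\tau(k))\,y^k\otimes\textstyle\bigwedge .$$
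If $N(k+e_i)=N(k)=m$, then $\tau(k+e_i)=\tau(k)\cap\{v_i=0\}$, and we let $y_i$ act on the $k$-th summand by the restriction map to the $(k+e_i)$-th one. Otherwise $y_i$ acts on it by zero. The operators $y_i,\theta_j$ commute, and $y_i\theta_i=0$. Hence
$$D'=\sum_i\theta_i\,\iota_{e_i},\qquad D''=\sum_iy_i\,\epsilon_i\wedge$$
are anticommuting differentials. An element of $\cF(\tau(k))_a\,y^k\otimes\bigwedge^c$ is given the bidegree $(a,a+c)$ and the \emph{weight} $a+c-\nu(k)$. Then $\cK_m(\cF)$ is a first quadrant double complex whose differentials preserve the weight. Acyclicity will refer to the total complex.

\begin{lemma}\label{euler}
If $\cK_m(\cF)$ is acyclic for all large $m$, then $Z(\cF)=0$.
\end{lemma}

\begin{proof}
Suppose $k_i>m$. Then $\langle k,v\rangle>m$ for every vertex with $v_i\neq0$. So $N(k)=m$ if and only if $N(k+e_i)=m$, and in that case $\tau(k)=\tau(k+e_i)$. Thus $y_i$ maps the $k$-th summand isomorphically to the $(k+e_i)$-th one. It also follows that $(1-t)^nS_{\tau,m}(t)$ is a Laurent polynomial.

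The differential $D''$ preserves the multidegree $k'=k-\sum_{i\in I}e_i$ of $y^k\otimes\epsilon_I$. By the above, its cohomology vanishes unless $0\le k'_i\le m$ for all $i$. The weight is $a-\nu(k')$, so the $D''$-cohomology is finite-dimensional in each weight. If the total complex is acyclic, the Euler characteristic of this cohomology is therefore zero in each weight.

For fixed $a$, the generating function of these Euler characteristics is
$$t^a\sum_\tau\dim\cF(\tau)_a\cdot(1-t)^nS_{\tau,m}(t).$$
Summing over $a$ in $\RR((t))$ gives $\sum_\tau\Hilb(\cF(\tau);t)S_{\tau,m}(t)=0$. Thus $Z(\cF)$ is a polynomial in $T$. It has degree at most $0$ and no constant term, so it is zero.
\end{proof}

\subsection{Acyclicity}

Let $F\subset\cV$ be a non-empty simplex. Introduce variables $\xi_v$ $(v\in\cV)$. Let $\cF_F(\tau)$ have as basis the monomials $\xi^a$ for which $F\cup\supp a$ is a simplex contained in $\tau$; all other monomials are set to zero. Let $\theta_i$ act as $\sum_vv_i\xi_v$.

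The sheaf $\cF_F$ is pure. Indeed, if $F\subset\tau$, then $\cF_F(\tau)$ is the face ring of the closed star of $F$ in the triangulation of $\tau$. This star is a ball, so the ring is Cohen--Macaulay, and hence free over the polynomial functions on $C_\tau$. Moreover each monomial spans a sheaf of vector spaces that equals $\RR$ on the faces containing a given face and $0$ elsewhere. Such a sheaf is flabby.

\begin{proposition}\label{acyc}
Assume that $F$ is the support of an element $b\in H(F)$, and that no critical simplex contains $F$. Then $\cK_m(\cF_F)$ is acyclic for all large $m$.
\end{proposition}

\begin{proof}
For $k\in\ZZ^n$ put $j_v(k)=\langle k,v\rangle-m$ for $v\in\cV$, and $j_{e_i}(k)=k_i-1$. The inequalities $j_u\ge0$ define the polyhedron $mP(\one/m)$. Take $m$ so large that Lemma \ref{tri}(2) applies to it. The complex $\cK=\cK_m(\cF_F)$ is the sum of the spaces $\xi^ay^k\otimes\bigwedge$ such that
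$$F\cup\supp a\in\cT,\qquad j(k)=0\text{ on }F\cup\supp a,\qquad j(k)\ge0\text{ on }\cA .$$
For a simplex $G\supset F$, define $\cK^G$ in the same way by the conditions
$$\supp a\subset G,\qquad j(k)=0\text{ on }F\cup\supp a,\qquad j(k)\ge0\text{ on }G .$$
Here $\xi_v$ and $y_i$ act by multiplication, and a product that violates the conditions is zero. There are morphisms of complexes $\cK\to\cK^G\to\cK^{G'}$ for $G\supset G'\supset F$. They keep a monomial if it is allowed in the target and kill it otherwise.

\medskip\noindent
{\it Step 1: the alternating \v Cech complex of the $\cK^G$, formed with the maximal simplices containing $F$, is a resolution of $\cK$.}

This is the usual proof of Demazure's vanishing theorem. Fix $(a,k)$ such that $E=F\cup\supp a$ is a simplex on which $j(k)=0$. Let $\Delta$ be the full simplicial complex on the set of maximal simplices containing $E$. Let $\Delta'\subset\Delta$ consist of the families whose intersection contains some $u$ with $j_u(k)<0$. The $(a,k)$-part of the \v Cech complex is $C^\bullet(\Delta,\Delta')\otimes\bigwedge$.

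The function
$$j(w)=\langle k,w\rangle-\min_{k'\in mP(\one/m)}\langle k',w\rangle$$
on $\RR^n_+$ is convex. It is linear on the cones of $\cT$ and takes the value $j_u(k)$ at their generators. Let $B$ be a small ball around a point in the relative interior of $\RR_+E$, where $j$ vanishes. Then $\Delta'$ is the nerve of the covering of the convex set $\{w\in B\cap\RR^n_+\mid j(w)<0\}$ by its intersections with the maximal cones. If this set is non-empty, then $\Delta'$ is contractible. By convexity the set is empty exactly when $j\ge0$ everywhere, that is, when $k\in mP(\one/m)$. This proves the claim.

It now suffices to show that each $\cK^G$ is acyclic.

\medskip\noindent
{\it Step 2: reduction to differential forms.}

For fixed $k$ put $R(k)=\{v\in G\cap\cV\mid j_v(k)=0\}$. On the $k$-part of $\cK^G$, the map $D'$ is the Koszul differential $\sum_{v\in R(k)}\xi_v\iota_v$ of $\RR[\xi_v:v\in R(k)]\otimes\bigwedge$. Since $R(k)$ is linearly independent, $\cK^G$ is quasi-isomorphic to its subcomplex
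\begin{equation}\label{forms}
\Bigl(\bigoplus_ky^k\otimes{\textstyle\bigwedge}R(k)^\perp,\ D''\Bigr),
\end{equation}
where $j(k)=0$ on $F$ and $j(k)\ge0$ on $G$.

Choose a maximal simplex $\widehat G\supset G$. Let $U\subset\CC^{\widehat G}$ be given by $z_u=0$ for $u\in F$ and $z_u\ne0$ for $u\notin G$. Let $\Omega^\bullet$ be the algebraic forms on $U$ with logarithmic poles along the divisors $z_u=0$, $u\in G\cap\cE$. Send $y^k$ to $\prod_{u\in\widehat G}z_u^{j_u(k)}$, and identify the basis of $(\RR^n)^*$ dual to $\widehat G$ with the symbols $dz_u/z_u$. Then $\epsilon_i$ becomes $dy_i/y_i$, and $D''$ becomes multiplication by $d(W|_U)$.

Grade $\Omega^\bullet$ by the exponents of $z$ modulo the image of the map $k\mapsto(\langle k,u\rangle)_u$ from $\ZZ^n$ to $\ZZ^{\widehat G}$, giving $dz_u/z_u$ degree zero. The complexification of \eqref{forms} is one homogeneous component of $(\Omega^\bullet,dW\wedge)$. This Koszul complex is acyclic if $dW$ has no zero as a section of the logarithmic cotangent bundle of $U$.

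\medskip\noindent
{\it Step 3: a zero of $dW$ gives a critical simplex.}

Let $z\in U$ be a zero, and put $E=\{u\mid z_u=0\}$, so that $F\subset E\subset G$. We have
$$\sum_iu_i\,y_i(z)=z_u\,\frac{\partial W}{\partial z_u}(z)=0$$
for all $u\in\widehat G$; for $u\in F$ this holds because $z_u=0$. As $\widehat G$ is a basis, all $y_i(z)$ vanish. So $E$ is interior.

For $v\in(E\cap\cV)\setminus F$, the derivative $\partial W/\partial z_v$ vanishes at $z$. Its non-zero terms at $z$ correspond to the directions in which $v$ is an apex of $E$, so their number is not one. By \eqref{apex}, no element of $F$ is an apex of $E$. Thus $E$ is critical, contrary to the assumption.
\end{proof}

For a compact face $\tau$ put
$$h_\tau(t)=(1-t)^{\dim\tau+1}\sum_{w\in C_\tau\cap\ZZ^n,\ \psi(w)\in\frac1d+\ZZ}t^{\lfloor\psi(w)\rfloor}.$$
Write each $w$ in terms of the simplex whose cone contains it, and separate the integer and fractional parts of the coefficients. This gives
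\begin{equation}\label{box}
\frac{h_\tau(t)}{(1-t)^{\dim\tau+1}}=\sum_bt^{\lfloor\sum b_v\rfloor}\Hilb(\cF_{\supp b}(\tau);t).
\end{equation}
Here $b$ runs over the elements of degree $1/d$ in the union of the groups $H(F)$, $F\subset\cV$, represented with $0\le b_v<1$. So $h_\tau$ is a polynomial. Counting lattice points on high levels of $\psi$, we get
\begin{equation}\label{vol}
h_\tau(1)=\Vol(\tau)\ \text{ if }d\mid N(\tau),\qquad h_\tau=0\ \text{ otherwise}.
\end{equation}
Let $\widehat h_\sigma$ be the transform (A2) of this family. These are weighted local $h^*$-polynomials of the kind used by Stapledon \cite{Sta}.

\begin{corollary}\label{summand}
Under the assumption of Theorem \ref{vanish}, $\widehat h_\sigma\neq0$ implies $Z(\cL_\sigma)=0$.
\end{corollary}

\begin{proof}
Decompose the sheaves in \eqref{box} by (A1). By (A2), $\widehat h_\sigma$ is the graded multiplicity of $\cL_\sigma$ on the right side. So a shift of $\cL_\sigma$ is a direct summand of $\cF_F$ for some $F=\supp b$ with $\deg b=1/d$. Every simplex $G\supset F$ has $d\mid N(G)$, so it is not critical. By Proposition \ref{acyc}, the direct summand $\cK_m(\cL_\sigma)$ is acyclic for large $m$, and Lemma \ref{euler} applies.
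\end{proof}

\subsection{Character sums}

Fix a place of good reduction and a character $\chi$ of $\FF_q^*$ of order $d$. Put
$$a_\tau=(1-q)^{\dim\tau+1}(q-1)^{-n}L_\tau,$$
and let $\widehat a_\tau$ be the transform (A2) at $t=q$.

\begin{lemma}\label{charsum}
If $\widehat h_\tau(1)=0$, then $\widehat a_\tau=0$.
\end{lemma}

\begin{proof}
Put $N=N(\tau)$. Let $P$ be the projective toric variety over $\FF_q$ of the polytope $\conv(0,\tau)$ in the lattice $\Lambda_\tau$, and let $U$ be its affine chart at the vertex $0$. Let $\IC$ be the $\ell$-adic intersection complex of $P$, normalized as in (A3). Cohomology is taken over $\overline\FF_q$.

The orbits of $U$ are the fixed point and the tori $\TT_\sigma$ with character lattices $\Lambda_\sigma$, for $\sigma\le\tau$. The function $f_\tau$ on $U$ vanishes at the fixed point and restricts to $f_\sigma$ on $\TT_\sigma$. We have $a_\sigma=(-1)^{\dim\sigma+1}\sum_{x\in\TT_\sigma(\FF_q)}\chi(f_\sigma(x))$. So (A3) gives
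$$\widehat a_\tau=(-1)^{\dim\tau+1}\sum_{x\in U(\FF_q)}{\rm Tr}({\rm Frob},\IC_x)\,\chi(f_\tau(x)).$$

The function $f_\tau$ has weight $N$ for the one-parameter subgroup $N\psi$. So the group $\boldsymbol\mu_N$ of $N$-th roots of unity acts on $Y=\{f_\tau=1\}$, and the $N$-th power map trivializes $f_\tau$ over $\mathbb G_m$. Each $R^if_{\tau!}\IC$ is therefore geometrically a sum of Kummer sheaves on $\mathbb G_m$, given by the characters of $\boldsymbol\mu_N$ in $H^i_c(Y,\IC)$. A non-trivial Kummer sheaf has no cohomology. By the trace formula, it suffices to show that no character $\kappa$ of order $d$ occurs in $H^\bullet_c(Y,\IC)$.

We claim that $\kappa$ can occur only in degree $\dim\tau$. By good reduction, the closure $\overline Y\subset P$ is an ample hypersurface transversal to all orbits. So $\IC$ restricts to the intersection complex of $\overline Y$. For $i<\dim\tau$, the group $H^i(\overline Y,\IC)$ comes from $P$ by the weak Lefschetz theorem. Hence $\boldsymbol\mu_N$, which lies in the torus, acts on it trivially. By Poincar\'e duality the same holds for $i>\dim\tau$. Further, the one-parameter subgroup fixes $P\setminus U$ pointwise. Being connected, it acts trivially on the stalks of $\IC$ there, so $\boldsymbol\mu_N$ acts trivially on $H^\bullet(\overline Y\setminus Y,\IC)$. The claim follows from the long exact sequence of the pair.

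It remains to compute the Euler characteristic of the $\kappa$-part. By (A5), $Y\cap\TT_\sigma$ has Euler characteristic $(-1)^{\dim\sigma}N(\sigma)\Vol(\sigma)$. The group $\boldsymbol\mu_N$ acts on it through a free action of its quotient of order $N(\sigma)$. A non-trivial element of this quotient has order prime to $q$, so its alternating trace on $H_c^\bullet$ is zero \cite[Theorem 3.2]{DLu}. By \eqref{vol}, the $\kappa$-part of this Euler characteristic is thus $(-1)^{\dim\sigma}h_\sigma(1)$. The cohomology sheaves of $\IC$ are equivariantly constant on each orbit, because the stabilizers in the torus are connected. Hence the multiplicity of $\kappa$ in $H_c^{\dim\tau}(Y,\IC)$ is
$$\sum_{\sigma\le\tau}(-1)^{\dim\tau-\dim\sigma}h_\sigma(1)\,g^*_{\sigma,\tau}(1)=\widehat h_\tau(1)=0 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
By (A1), (A2) and Corollary \ref{summand},
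$$\sum_\tau\frac{h_\tau(t)}{(1-t)^{\dim\tau+1}}S_\tau(t,T)=\sum_\sigma\widehat h_\sigma(t)\,Z(\cL_\sigma)=0 .$$
Put $T=t^{-s}$, multiply by $(t-1)^{n+1}$ and let $t\to1$. By \eqref{vol} and \eqref{top} we obtain $Z^{(d)}_{{\rm top},f}=0$.

In the $p$-adic case we may assume that $\chi$ is a character of $\FF_q^*$. Then \eqref{padic} becomes
$$Z_f(\chi,s)=(1-q^{-1})^n\sum_\sigma\widehat a_\sigma\,Z(\cL_\sigma)\big|_{t=q,\ T=q^{-s}} .$$
Each term vanishes, by Lemma \ref{charsum} or by Corollary \ref{summand}.
\end{proof}

\section{Orders of eigenvalues and blocks}\label{s5}

\subsection{Motivation and results}

For a simplex $F$ put
$$\ell(F)=\sum_{V\text{-simplices }E\supset F}(-1)^{n-|E|}.$$
This is the value at $1$ of a relative version of Stanley's local $h$-polynomial \cite{St,At}. For convenient $f$, formula \eqref{var} can be regrouped so that each $b$ contributes the eigenvalue $\exp(2\pi i\deg b)$ with multiplicity $\ell(\supp b)$; see \cite{Sta,LPS}. So we look for elements $b$ of large order for which $\ell$ does not vanish.

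\begin{theorem}\label{block}
Let $G$ be maximal among the critical simplices. There is $b\in H(G)$ such that $\deg b$ has order $N(G)$ or $N(G)/2$ and
$$\ell\bigl(\supp b\cup(G\cap\cE)\bigr)>0 .$$
Under the additional assumption of Theorem \ref{main}, the order can be taken to be $N(G)$.
\end{theorem}

\subsection{Positivity}

The two lemmas of this subsection adapt the criterion of \cite{LPS}, which deduces the non-vanishing of a local $h$-polynomial from a so-called full partition by computing an intersection number.

\begin{lemma}\label{pos}
For every simplex $F$ we have $\ell(F)\ge0$. If the map $H_c^\bullet(X_F;\QQ)\to H^\bullet(X_F;\QQ)$ is non-zero, then $\ell(F)>0$.
\end{lemma}

\begin{proof}
Let $I$ be the set of coordinates that vanish on $F$. The functions $y_i$ $(i\in I)$ define a proper toric fibration $X_F\to\CC^I$. By (A4), the direct image of the constant sheaf is $\bigoplus_{R\subset I}V_R\otimes\QQ_{\CC^R}$, where the $V_R$ are vector spaces in even degrees.

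The orbit $O_E$, for $E\supset F$, maps onto the torus $(\CC^*)^R$, where $R$ is the set of coordinates vanishing on $E$. Its fibers are tori, and they are points exactly when $E$ is a $V$-simplex. Taking Euler characteristics of fibers, we see that $\sum_{R'\supset R}\dim V_{R'}$ is the number of $V$-simplices $E\supset F$ whose set of vanishing coordinates is $R$. M\"obius inversion gives $\dim V_\varnothing=\ell(F)$. Finally, $H_c^\bullet(\CC^R)\to H^\bullet(\CC^R)$ is zero for $R\neq\varnothing$.
\end{proof}

For the rest of the section $G$ is a maximal critical simplex and $A$ is its set of apices.

\begin{lemma}\label{maxcrit}
The simplex $G\setminus A$ is a $V$-simplex. If $G=F\sqcup A\sqcup F_1\sqcup F_2$, where $G\setminus F_1$ and $G\setminus F_2$ are interior, then $\ell(F)>0$.
\end{lemma}

\begin{proof}
For $v\in A$ let $I_v$ be the set of directions in which $v$ is an apex. These sets are disjoint, and $|I_v|\ge2$. The divisor of the function $\sum_{i\in I_v}y_i$ on $X$ is $D_v+B_v$, where $D_v=X_{\{v\}}$ and $B_v$ is effective. In the chart of a maximal simplex $\widehat G\supset G$, the equation of $B_v$ is
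\begin{equation}\label{Bv}
\sum_{i\in I_v}\ \prod_{u\in\widehat G\setminus G}z_u^{u_i}=0 .
\end{equation}

Put $Z=X_G\cap\bigcap_{v\in A}B_v$, and suppose that $Z$ meets $O_E$. Then $E\supset G$ is interior, and its apices lie in $A$. The terms of \eqref{Bv} that do not vanish on $O_E$ correspond to the directions in which $v$ is an apex of $E$, so their number is not one. Thus $E$ is critical, and $E=G$. So the complete variety $Z$ lies in the torus $O_G$, and it is finite.

On $O_G$ the equations \eqref{Bv} read $1+\sum_{i\in I_v\setminus\{i_v\}}y_i/y_{i_v}=0$, for any choice of $i_v\in I_v$. The characters $y_i/y_{i_v}$ of $O_G$ are independent. So $Z$ is non-empty of dimension $n-|G|-|A|$, and
$$|A|=n-|G|\ge\sum_{v\in A}(|I_v|-1).$$
Hence all $|I_v|=2$. The $n-2|A|$ elements of $G\setminus A$ vanish in the $2|A|$ coordinates of $\bigcup I_v$, so they form a $V$-simplex.

The effective $\QQ$-Cartier divisors $B_v$ meet the complete variety $X_G$, of dimension $|A|$, in a finite non-empty set. Therefore
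$$X_G\cdot\prod_{v\in A}D_v=(-1)^{|A|}X_G\cdot\prod_{v\in A}B_v\ne0 .$$
The subvarieties $X_{G\setminus F_1}$ and $X_{G\setminus F_2}$ of $X_F$ are complete. The class of the first is a positive multiple of $\prod_{u\in A\cup F_2}D_u$. Its value on the second is a positive multiple of the number above. So this class is non-zero. It comes from $H_c^\bullet(X_F;\QQ)$, and Lemma \ref{pos} applies.
\end{proof}

\subsection{Blocks}

Put $G_0=(G\cap\cV)\setminus A$, and let $\RR^I$ be the span of $G\setminus A$. For a coordinate $i$ put $G(i)=\{u\in G\mid u_i\neq0\}$; this set is non-empty. For $J\subset G_0$ put
$$I(J)=\{i\mid G(i)\subset J\}\subset I .$$
Since $G_0$ contains no apex, $\sum_{u\in J}u_i\ge2$ for $i\in I(J)$. We say that $J$ \emph{splits} if $J=J_1\sqcup J_2$ with $I(J_1)=I(J_2)=\varnothing$. This means that $G\setminus J_1$ and $G\setminus J_2$ are interior.

The matrix $(u_i)_{u\in G\setminus A,\ i\in I}$ is invertible, so $|I(J)|\le|J|$. We call $J$ \emph{square} if equality holds. In that case the matrix $E_J=(u_i)_{u\in J,\ i\in I(J)}$ is invertible too. We have $I(J\cap J')=I(J)\cap I(J')$ and $I(J\cup J')\supset I(J)\cup I(J')$. Counting elements shows that the intersection of two square sets is square.

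\begin{definition}
A \emph{block} is a minimal non-empty square set. It is \emph{rigid} if it does not split.
\end{definition}

Distinct blocks are disjoint. The proof of the second part of the next lemma extends Seymour's argument on two-colourings of hypergraphs \cite{Se}.

\begin{lemma}\label{split}
\begin{enumerate}
\item A rigid block $J$ satisfies $|\det E_J|\ge\min_{i\in I(J)}\sum_{u\in J}u_i\ge2$.
\item A set $\Phi\subset G_0$ that contains no rigid block splits.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The system $\sum_{u\in J}c_uu_i=|\det E_J|$, $i\in I(J)$, has an integer solution. If the inequality failed, the sets $\{c_u\ge1\}$ and $\{c_u\le0\}$ would split $J$.

(2) We use induction on $|\Phi|$, the empty set being trivial. It suffices to find a non-zero $c\in\RR^\Phi$ that, on each $G(i)$ with $i\in I(\Phi)$, either vanishes identically or takes both signs. Indeed, the zero set of $c$ splits by induction, and we add $\{c>0\}$ to one part and $\{c<0\}$ to the other.

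If $\Phi$ is not square, take a non-zero solution of the equations $\sum_uc_uu_i=0$, $i\in I(\Phi)$. If $\Phi$ is square, it contains a block $J$, which splits as $J_1\sqcup J_2$. Put $c=1$ on $J_1$ and $c=-1$ on $J_2$. Define $c$ on $\Phi\setminus J$ by the equations $\sum_uc_uu_i=0$, $i\in I(\Phi)\setminus I(J)$. They are solvable, because their matrix is a diagonal block of the invertible block triangular matrix $E_\Phi$.
\end{proof}

\subsection{The proof of Theorem \ref{block}}

We need an element of large degree that is non-zero on every rigid block. As in the treatment of corners in \cite[Section 6]{ELT}, we work one prime at a time and let each block be handled by a prime dividing its determinant.

\begin{lemma}\label{arith}
Let $H\to H_1\times\dots\times H_r$ be a surjection of finite abelian groups with all $H_a\ne0$. Let $\deg:H\to\QQ/\ZZ$ be a homomorphism whose image has order $N$. Then there is $b\in H$ whose components in the $H_a$ are all non-zero and whose degree has order $N$ or $N/2$. If at most one $H_a$ has order $2$, the order can be taken to be $N$.
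\end{lemma}

\begin{proof}
For each $a$ choose a prime $p_a$ such that the $p_a$-primary part of $H_a$ is non-zero, and has order at least $3$ unless $|H_a|=2$. For a prime $p$, let $H_{(p)}$ be the $p$-primary part of $H$. Let $Y_p\subset H_{(p)}$ be the non-empty set of elements whose $a$-th component is non-zero whenever $p_a=p$.

In a group of order at least $3$, every element is a difference of two non-zero elements. In a group of order $2$ this holds for $0$. By surjectivity, $Y_p-Y_p$ contains every element of $H_{(p)}$ whose components in the groups $H_a$ of order $2$ vanish. Hence $Y_p$ generates $H_{(p)}$ for odd $p$. The subgroup generated by $Y_2$ contains $2H_{(2)}$, and it equals $H_{(2)}$ if at most one $H_a$ has order $2$.

The subgroups of a cyclic $p$-group form a chain. So some $b_p\in Y_p$ has a degree that generates the same group as $\deg Y_p$. Take $b=\sum_pb_p$.
\end{proof}

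\begin{proof}[Proof of Theorem \ref{block}]
By \eqref{apex} and Lemma \ref{maxcrit}, the map $b\mapsto\sum b_uu$ identifies $H(G)$ with $\ZZ^I/\ZZ(G\setminus A)$. Let $J_1,\dots,J_r$ be the rigid blocks. Let $H_a$ be the quotient of $\ZZ^{I(J_a)}$ by the rows of $E_{J_a}$; it is non-zero by Lemma \ref{split}(1). The sets $I(J_a)$ are disjoint, so the coordinate projections induce a surjection $H(G)\to\prod H_a$. The $a$-th component of $b$ is zero if $b$ vanishes on $J_a$.

Take $b$ from Lemma \ref{arith}. Then $\Phi=G_0\setminus\supp b$ contains no rigid block, so it splits as $F_1\sqcup F_2$. With $F=\supp b\cup(G\cap\cE)$ we have $G=F\sqcup A\sqcup F_1\sqcup F_2$. Lemma \ref{maxcrit} gives $\ell(F)>0$.

If $|H_a|=2$, then $\sum_{u\in J_a}u_i=2$ for some $i\in I(J_a)$, by Lemma \ref{split}(1). So $x_i$ occurs at a vertex with exponent $1$ or $2$. Under the additional assumption this happens for at most one $a$.
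\end{proof}

\section{Nearby eigenvalues for non-convenient Newton polyhedra}\label{s6}

The singularities of $f$ near the origin may be degenerate \cite[Section 7]{ELT}, so we cannot apply Varchenko's formula to them. As in Esterov's work \cite{E}, we detect their eigenvalues from strata that lie over the origin. We do this by integrating $\mu_\lambda$ over the Milnor fibers of auxiliary functions. For simplicial Newton polyhedra, compare the formula for nearby eigenvalues in \cite{LPS}.

\begin{theorem}\label{near}
Let $G$ be a simplex, and let $b\in H(G)$ satisfy $\ell(\supp b\cup(G\cap\cE))>0$. Then $\exp(2\pi i\deg b)$ is a nearby monodromy eigenvalue of $f$.
\end{theorem}

The number $1$ is always an eigenvalue, on $H^0$. So we fix a non-zero $\alpha\in\QQ/\ZZ$ and put $\lambda=\exp(2\pi i\alpha)$.

\subsection{The function $\mu_\lambda$ on a toric resolution}

Consider a subset $I$ such that $f$ does not vanish on $\CC^I$. The restriction of $f$ is non-degenerate, with Newton polyhedron $\Gamma\cap\RR^I$. For $k\in\RR^I_+$, the symbols $N(k)$ and $\tau(k)$ now refer to this polyhedron. Choose a regular fan $\Sigma_I$ refining its dual fan. Let $\pi_I$ be the corresponding toric modification of $\CC^I$. Let $O_\gamma$ be the orbit of a cone $\gamma\in\Sigma_I$, and let $Z_f$ be the closure of the zero set of $f$ in the open torus. We identify rays with their primitive generators.

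Near the origin,
\begin{equation}\label{acampo}
\mu_\lambda(x)=\sum_I\ \sum_{\substack{\text{rays }\rho\in\Sigma_I\\ N(\rho)>0,\ \lambda^{N(\rho)}=1}}\eu\bigl(\pi_I^{-1}(x)\cap O_\rho\setminus Z_f\bigr).
\end{equation}
This is A'Campo's formula \cite{AC}, applied to each torus $(\CC^*)^I$ separately. Indeed, $\mu_\lambda$ is additive over these tori, and nearby cycles commute with proper direct images \cite[Section 4.2]{Di}. Near $\pi_I^{-1}(0)$, the toric divisors and $Z_f$ have normal crossings. A point contributes only if it lies on exactly one of these divisors, and the points of $Z_f$ contribute only to the eigenvalue $1$.

The following consequence will be used for the examples.

\begin{lemma}\label{support}
Suppose that $\mu_\lambda(x)\ne0$ for some $x$ near $0$. Then $\Gamma$ has a facet whose primitive normal $\rho$ satisfies $N(\rho)>0$, $\lambda^{N(\rho)}=1$, and $\rho_i=0$ whenever $x_i\ne0$.
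\end{lemma}

\begin{proof}
Take a non-zero term of \eqref{acampo}. Then $x\in\CC^I$, and for $i\in I$ we have $x_i\neq0$ exactly when $\rho_i=0$. Suppose that $\tau(\rho)$ is not a facet of $\Gamma\cap\RR^I$. Then its dual cone contains an integer vector $k$ not proportional to $\rho$, and $k_i=0$ whenever $\rho_i=0$. The one-parameter subgroup $k$ acts on $\pi_I^{-1}(x)\cap O_\rho\setminus Z_f$ without fixed points, so the term is zero, a contradiction.

Thus $\tau(\rho)$ is a facet. Some facet inequality of $\Gamma$ restricts to a positive integer multiple of the inequality $\langle\rho,\cdot\rangle\ge N(\rho)$, and this facet has the stated properties.
\end{proof}

\subsection{Integration over auxiliary Milnor fibers}

For $Q\subset\cE$ put
$$\beta_Q=\sum_{V\text{-simplices }E,\ E\cap\cE=Q}(-1)^{|E|}\,\#\{b\in H(E)\mid\deg b=\alpha\}.$$
The cardinality is $|H(E)|/N(E)$ if $\lambda^{N(E)}=1$, and $0$ otherwise.

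\begin{proposition}\label{beta}
If $\mu_\lambda$ vanishes near the origin, then $\beta_Q=0$ for all $Q$.
\end{proposition}

\begin{proof}
By \eqref{var} we have $\beta_\varnothing=-\mu_\lambda(0)=0$.

Take positive integers $M_i$ with $\varepsilon=(1/M_1,\dots,1/M_n)\in\mathcal U$. Let $\varphi=\sum c_ix_i^{M_i}$ have generic coefficients, and let $\mathcal M$ be its Milnor fiber at $0$. We claim that
\begin{equation}\label{int}
\int_{\mathcal M}\mu_\lambda\,d\eu=\sum_{Q\neq\varnothing}\beta_Q\prod_{e_i\in Q}M_i .
\end{equation}
The allowed vectors $(M_i)$ are Zariski dense, so this implies the proposition.

We integrate the $I$-th term of \eqref{acampo}. For $k\in\RR_+^I$ put $N'(k)=\min_{i\in I}M_ik_i$. Let $\tau'(k)$ be the convex hull of the points $M_ie_i$ at which the minimum is attained. Choose $\Sigma_I$ so that $N'$ is also linear on its cones. By Bertini's theorem, the toric divisors, $Z_f$ and $Z_\varphi$ have normal crossings near $\pi_I^{-1}(0)$.

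Use again the compatibility of nearby cycles with $\pi_I$. The integral of the term of $\rho$ is then the integral, over the points of $\pi_I^{-1}(0)$, of the Euler characteristic of the part of the local Milnor fiber of $\varphi\circ\pi_I$ that lies in $O_\rho\setminus Z_f$. This part is empty if $N'(\rho)>0$. Let $N'(\rho)=0$, and consider a point of $\pi_I^{-1}(0)$ on the divisor of $\rho$. It also lies on the divisor of a ray $\rho'$ with $N'(\rho')>0$. The local Euler characteristic is $N'(\rho')$ if the point lies on no third divisor, and $0$ otherwise.

Call a cone $\gamma=\langle\rho,\rho'\rangle$ of $\Sigma_I$ \emph{admissible} if $N'(\rho)=0$, $N(\rho)>0$ and $N'(\rho')>0$. We have shown that the $I$-th term contributes
\begin{equation}\label{twocones}
\sum_{\gamma\text{ admissible},\ \lambda^{N(\rho)}=1}N'(\rho')\,\eu\bigl(O_\gamma\setminus(Z_f\cup Z_\varphi)\bigr).
\end{equation}

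Let $\tau$ and $\tau'$ be the faces given by the relative interior of $\gamma$. By (A5), the Euler characteristic in \eqref{twocones} is $(-1)^{|I|}$ times the normalized volume of the Cayley polytope of $\tau$ and $\tau'$. The map $(\rho,\rho'):\ZZ^I\to\ZZ^2$ is surjective. It sends $\tau$ to $(N(\rho),N(\rho'))$ and $\tau'$ to $(0,N'(\rho'))$. So the normalized $|I|$-dimensional volume of $\conv(0,\tau,\tau')$ is $N(\rho)N'(\rho')$ times that of the Cayley polytope. The term of $\gamma$ is therefore
\begin{equation}\label{pyr}
(-1)^{|I|}\,\Vol\conv(0,\tau,\tau')\,/\,N(\rho).
\end{equation}

Choose $\delta>0$ so small that Lemma \ref{tri} applies to $\delta\varepsilon$, and that $N'-\delta N$ is positive on every ray of $\Sigma_I$ on which $N'$ is positive. The inequalities labelled by $\cA\cap\RR^I$ say that $N\ge1$ and $N'\ge\delta$. An admissible cone contains a unique point $k$ with $N(k)=1$ and $N'(k)=\delta$, and this point is in its relative interior. By Lemma \ref{tri}(3), the simplices in $\RR^I$ that are active at $k$ triangulate $\conv(\tau,\tau')$, once each $e_i$ is replaced by $M_ie_i$. Such a simplex $E$ that spans $\RR^I$ meets both $\cV$ and $\cE$. It has $N(E)=N(\rho)$, because $\rho/N(\rho)$ equals $1$ on $E\cap\cV$ and $0$ on $E\cap\cE$. It contributes
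$$(-1)^{|E|}\,\frac{|H(E)|}{N(E)}\prod_{e_i\in E}M_i$$
to \eqref{pyr}.

Conversely, let $E$ span $\RR^I$ and meet both $\cV$ and $\cE$. It is active at a unique point $k\in\RR^I$, and by Lemma \ref{tri}(2) we have $N(k)=1$ and $N'(k)=\delta$. The polytope $\tau(k)+\tau'(k)$ has dimension at least $|I|-2$, so the smallest cone of $\Sigma_I$ containing $k$ has dimension at most $2$. The function $N'-\delta N$ vanishes at $k$ and is positive on one ray of this cone. So it is negative on a second ray, and the cone is admissible. Thus each such $E$ arises exactly once, which proves \eqref{int}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{near}]
Let $\alpha=\deg b\neq0$ and $Q=G\cap\cE$. If $\lambda$ is not a nearby eigenvalue, then $\mu_\lambda$ vanishes near $0$. Proposition \ref{beta} and a change in the order of summation give
$$0=(-1)^n\sum_{Q'\supset Q}\beta_{Q'}=\sum_{b'}\ell(\supp b'\cup Q).$$
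Here $b'$ runs over the elements of degree $\alpha$ in the union of the groups $H(E)$ such that $\supp b'\cup Q\in\cT$. All terms are non-negative by Lemma \ref{pos}, and the term of $b$ is positive. This is a contradiction.
\end{proof}

\section{The holomorphy conjecture in arbitrary dimension}\label{s7}

\subsection{The proof of the main theorem}

Under either assumption of Theorem \ref{main}, Theorem \ref{vanish} provides a critical simplex whose lattice distance is divisible by $d$. Let $G$ be a maximal critical simplex containing it, so that $d\mid N(G)$. By Theorems \ref{block} and \ref{near}, there is a nearby eigenvalue of order $N(G)$ or $N(G)/2$. Under the additional assumption there is one of order $N(G)$. This proves Theorem \ref{main}. Corollary \ref{odd} follows, since almost all places are of good reduction. \qed

\subsection{Even orders $d\ge4$}

We prove Proposition \ref{sharp} for $r\ge2$. Order the variables as $(x_1,x_2,y,z)$. Let $A,B,C,D$ be the exponents of the four monomials
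$$x_2^2y^{r-2}z^{r-1},\qquad x_1^2y^{r-1}z^{r-1},\qquad y^rz^r,\qquad y^{r-1}z^{r+2}$$
of $f_r$. They are linearly independent, so $f_r$ is non-degenerate. The facet normals of $\Gamma$ are the coordinate vectors, with $N=0,\,0,\,r-2,\,r-1$, and
$$\rho_0=(0,1,2,0),\qquad\rho_1=(1,1,0,2),\qquad\rho_2=(3,5,4,2),$$
with $N=2r-2,\ 2r,\ 6r$. The vertices on these three facets are $ABD$, $ABC$ and $ABCD$ respectively.

\medskip\noindent
{\it Eigenvalues.} Let $2r$ divide $\ord\lambda$. We show that $\mu_\lambda=0$. Since $f_r$ is weighted homogeneous, it suffices to work near the origin. By Lemma \ref{support}, it suffices to consider the $y$-axis.

At the origin the $V$-faces are $CD$, $ACD$, $BCD$ and $ABCD$. Their lattice distances are $3r,6r,6r,6r$, and their volumes are $1,1,1,2$. So $\zeta_{f_r,0}=(1-t^{3r})^{-1}$.

At another point of the $y$-axis the germ is non-degenerate, with vertices $z^r$, $x_1^2z^{r-1}$ and $x_2^2z^{r-1}$. Its $V$-faces are one vertex, two edges and the triangle. Their lattice distances are $r,2r,2r,2r$, and their volumes are $1,1,1,2$. The monodromy zeta function is $1-t^r$.

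As $2r$ divides neither $r$ nor $3r$, the number $\lambda$ is not an eigenvalue at any point.

\medskip\noindent
{\it The topological zeta function.} A face with $2r\mid N(\tau)$ does not lie in the facet of $\rho_0$, so it contains $C$. The condition then says that $k_y+k_z$ is even for every integer $k$ that is constant on $\tau$. This holds exactly for $BC$, $ABC$, $BCD$, $ACD$ and $ABCD$.

The dual cones of $BCD$ and $ACD$ are the regular cones $\langle\rho_2,e_2\rangle$ and $\langle\rho_2,e_1\rangle$. So the terms of the last three faces in \eqref{top} cancel. The faces $ABC$ and $BC$ have volume $1$. Their dual cones $\langle\rho_1,\rho_2\rangle$ and $\langle\rho_1,\rho_2,e_2\rangle$ have multiplicities $2$ and $4$. Hence
$$Z^{(2r)}_{{\rm top},f_r}(s)=\frac{2-4}{(2rs+4)(6rs+14)}=\frac{-1}{2(rs+2)(3rs+7)} .$$

\medskip\noindent
{\it The Igusa zeta function.} Let $\chi$ have order $2r$, and let $\eta=\chi^r$ be the quadratic character. Scaling by $\rho_0$ shows that $L_\tau=0$ if $C\notin\tau$. Write
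$$f_r=(yz)^r(1+u_A+u_B+u_D),\qquad u_A=\frac{x_2^2}{y^2z},\quad u_B=\frac{x_1^2}{yz},\quad u_D=\frac{z^2}y .$$
A triple $u\in(\FF_q^*)^3$ has $(q-1)(1+\eta(u_Au_Bu_D))$ preimages in $(\FF_q^*)^4$, and $\eta(yz)=\eta(u_B)$. So for $C\in\tau$,
$$L_\tau=(q-1)\sum_u\bigl(\eta(u_B)+\eta(u_Au_D)\bigr)\,\chi\Bigl(1+\sum_{v\in\tau\cap\{A,B,D\}}u_v\Bigr).$$
Put $j_\chi=\sum_u\eta(u)\chi(1+u)$ and $j'=\sum_{u,u'}\eta(uu')\chi(1+u+u')$. The Jacobi sum $j_\chi$ has absolute value $\sqrt q$. Using $\sum_{u\neq0}\chi(c+u)=-\chi(c)$, we find
\begin{gather*}
L_{BC}=(q-1)^3j_\chi,\qquad L_{ABC}=L_{BCD}=-(q-1)^2j_\chi,\\
L_{ACD}=(q-1)^2j',\qquad L_{ABCD}=(q-1)(j_\chi-j'),
\end{gather*}
and the other sums vanish. We have $S_{ACD}=S_{BCD}=S_{ABCD}/(q-1)$, so the terms of these three faces in \eqref{padic} cancel. This leaves $q^{-4}(q-1)^2j_\chi\bigl((q-1)S_{BC}-S_{ABC}\bigr)$.

The vectors $k$ in these two series satisfy
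$$2k_1=k_y+k_z,\qquad0<k_y<2k_z,\qquad2k_2\ge2k_y+k_z,$$
with equality in the last condition exactly for $ABC$. Summation over $k_2$ gives zero when $k_z$ is even. We obtain
\begin{equation}\label{series}
Z_{f_r}(\chi,s)=q^{-4}(q-1)^2j_\chi\sum_{\substack{k_y,\,k_z\text{ odd}\\0<k_y<2k_z}}q^{(1-5k_y-4k_z)/2}\,q^{-r(k_y+k_z)s}.
\end{equation}
This rational function of $q^{-s}$ has infinitely many non-zero Taylor coefficients, so it has a pole.

\subsection{The order $d=2$}

The exponents of $f_1=w^3+wf_2$ are linearly independent as well. Its compact faces are the vertex $w^3$ and, for each compact face $\tau$ of $f_2$, the translate $w\tau$ and the pyramid $\widetilde\tau=\conv(w^3,w\tau)$. The first two kinds have lattice distances $3$ and $1$. If $N(\tau)$ is odd, then so is $N(\widetilde\tau)$. If $N(\tau)$ is even, then
$$N(\widetilde\tau)=\tfrac32N(\tau),\qquad\Vol(\widetilde\tau)=2\Vol(\tau),\qquad J_{\widetilde\tau}(s)=J_\tau\bigl(\tfrac{3s+1}2\bigr),$$
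because the dual cone of $\widetilde\tau$ consists of the vectors $(k,N(k)/2)$ with $k$ in the dual cone of $\tau$. Thus \eqref{top} gives
$$Z^{(2)}_{{\rm top},f_1}(s)=-2Z^{(4)}_{{\rm top},f_2}\bigl(\tfrac{3s+1}2\bigr)=\frac1{3(s+1)(9s+10)} .$$

The only facet normals with positive even $N$ are $(\rho_1,2)$ and $(\rho_2,6)$. So for eigenvalues of even order it again suffices to consider the $y$-axis. At its points all $V$-faces of $f_2$ have even lattice distance, and \eqref{var} gives
$$\zeta_{f_1,x}(t)=(1-t^3)\,\zeta_{f_2,x}(t^{3/2})^{-2}.$$
This is $(1-t^3)(1-t^9)^2$ at the origin and $(1-t^3)^{-1}$ at the other points. So all monodromy eigenvalues of $f_1$ have odd order.

Finally let $q\equiv1\pmod4$, and let $\chi$ run over the two characters of order $4$. The substitution $u=w^2$ gives, for $c\in\FF_q$,
$$\sum_w\eta(w^3+wc)=\sum_\chi i_\chi\,\chi(c),\qquad i_\chi=\sum_u\overline\chi(u)\eta(1+u).$$
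The faces $w^3$ and $w\tau$ have zero character sums. Hence
$$Z_{f_1}(\eta,s)=q^{-1}\sum_\chi i_\chi\,Z_{f_2}\bigl(\chi,\tfrac{3s+1}2\bigr).$$
For both characters $i_\chi=\chi(-1)\overline{j_\chi}$, so the two products $i_\chi j_\chi=\chi(-1)q$ are equal and non-zero. By \eqref{series}, $Z_{f_1}(\eta,s)$ has a pole. This completes the proof of Proposition \ref{sharp}. \qed

\section{Appendix: some facts on toric varieties}

For compact faces $\sigma\le\tau$, let $g_{\sigma,\tau}(t)$ be Stanley's $g$-polynomial of the interval $[\sigma,\tau]$ of the face lattice. Let $g^*_{\sigma,\tau}(t)$ be that of the opposite poset.

\medskip\noindent
{\bf (A1)} \cite{BBFK,BL}. A \emph{sheaf} on a fan assigns to each cone a finitely generated graded module over the ring of polynomial functions on that cone, with compatible restriction maps to faces. Linear functions have degree $1$. The sheaf is \emph{pure} if these modules are free and the sheaf is flabby, that is, compatible sections over the proper faces of a cone extend to the cone. Every pure sheaf is a finite direct sum of shifts of indecomposable pure sheaves, one for each cone. The sheaf $\cL_\sigma$ attached to $C_\sigma$ vanishes on the cones not containing $C_\sigma$, and
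$$\Hilb(\cL_\sigma(\tau);t)=\frac{g_{\sigma,\tau}(t)}{(1-t)^{\dim\tau+1}}\qquad(\sigma\le\tau).$$
Our sheaves vanish on the zero cone, so its indecomposable sheaf never occurs.

\medskip\noindent
{\bf (A2)} \cite[Section 8]{St}. The triangular matrices $(g_{\sigma,\tau})$ and $((-1)^{\dim\tau-\dim\sigma}g^*_{\sigma,\tau})$ are inverse to each other. So for a family $(a_\tau)$ the following relations are equivalent:
$$\widehat a_\tau=\sum_{\sigma\le\tau}(-1)^{\dim\tau-\dim\sigma}a_\sigma\,g^*_{\sigma,\tau}(t),\qquad a_\tau=\sum_{\sigma\le\tau}\widehat a_\sigma\,g_{\sigma,\tau}(t).$$

\medskip\noindent
{\bf (A3)} \cite[Section 6]{DL1}, \cite{dC}. Normalize the intersection complex of ${\rm Spec}\,\FF_q[C_\tau\cap\ZZ^n]$ to be $\overline\QQ_\ell$ in degree $0$ on the open torus. Its stalk at a rational point of the orbit $\TT_\sigma$ lies in even degrees. The dimension in degree $2i$ is the coefficient of $t^i$ in $g^*_{\sigma,\tau}$, and all Frobenius eigenvalues in this degree equal $q^i$.

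\medskip\noindent
{\bf (A4)} \cite[Theorem 5.1]{dCMM}. Let $X\to\CC^I$ be a proper toric morphism that is surjective on the lattices of one-parameter subgroups, with $X$ simplicial. Then the derived direct image of $\QQ_X$ is a direct sum of even shifts of constant sheaves on coordinate subspaces.

\medskip\noindent
{\bf (A5)} \cite{Kh}; see \cite[Section 2]{DL1} for hypersurfaces in arbitrary characteristic. In a torus of dimension $m\geq1$, a hypersurface that is non-degenerate for all faces of its Newton polytope $\Delta$ has Euler characteristic $(-1)^{m-1}\Vol(\Delta)$, where the volume is $m$-dimensional. Over $\CC$, consider two such hypersurfaces whose intersection is non-degenerate too, with polytopes $\Delta$ and $\Delta'$. The complement of their union has Euler characteristic $(-1)^m\sum_{a=0}^m\Delta^a\Delta'^{\,m-a}$, where the products are normalized mixed volumes. The sum is the normalized $(m+1)$-dimensional volume of the Cayley polytope $\conv(\Delta\times\{0\},\Delta'\times\{1\})$. This also holds for $m=0$.

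\end{document}
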